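\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\lrar}{\longrightarrow}
\newcommand{\llar}{\longleftarrow}
\newcommand{\wtl}{\widetilde}
\newcommand{\ovl}{\overline}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\qc}{qc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Chow's Lemma for Coherent Cohomology}
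\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chow's lemma replaces a proper scheme by a projective one, at the price of changing its coherent cohomology. We show that this price need not be paid. Every proper algebraic space $X$ over a noetherian ring receives a morphism $f$ from a projective scheme of the same dimension such that $Rf_*\OO = \OO_X$ and $f$ is an isomorphism over a dense open subspace. No resolution of singularities is used. Over a field which is not algebraic over a finite field we also prove a coherent analogue of Jouanolou's trick: every scheme of finite type, separated or not, receives a morphism with $Rf_*\OO=\OO$ from a quasi-projective scheme.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $R$ be a noetherian ring and let $X$ be a proper algebraic space over $R$ (the main case to keep in mind is that of a scheme over a field). Chow's lemma provides a projective $R$-scheme $Y$ and a surjection $Y \lrar X$ which is an isomorphism over a dense open subspace. Theorems on coherent sheaves are then usually carried from $Y$ to $X$ by d\'evissage. Some such argument is needed because $Y$ does not have the cohomology of $X$.

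\begin{define}
A morphism $f: Y \lrar X$ is \textbf{acyclic} if the natural map
$$ \OO_X \lrar Rf_*\OO_Y $$
is an isomorphism.
\end{define}

Acyclic morphisms are stable under composition and flat base change. By the projection formula they preserve the cohomology of every quasi-coherent complex. The problem we address is whether the morphism in Chow's lemma can be chosen acyclic. The answer is positive, with no assumption on the singularities or on the characteristic:

\begin{thm}[Acyclic Chow Lemma]\label{chow}
Let $X$ be a proper algebraic space over $R$ and let $U \subseteq X$ be an open subspace which is a quasi-projective $R$-scheme. Then there exist a \textbf{projective} $R$-scheme $X'$ with $\dim X' = \dim X$ and an \textbf{acyclic} morphism
$$ f: X' \lrar X $$
which is an isomorphism over $U$.
\end{thm}

\begin{rem}
One can always take $U$ dense. If $X$ is only separated and of finite type we may apply the theorem to a compactification (see~\cite{clo}) and restrict to $X$. This gives a proper acyclic morphism $X' \lrar X$, an isomorphism over $U$, with $X'$ quasi-projective.
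\end{rem}

\begin{cor}\label{embedding}
For $f$ as in Theorem~\ref{chow} the tensor functor $Lf^*: D_{\qc}(X) \lrar D_{\qc}(X')$ is fully faithful, and it takes each perfect complex to an object represented by a bounded complex of vector bundles. If $X$ is regular then $\Perf(X)$ is a semi-orthogonal component of $\Perf(X')$.
\end{cor}
\begin{proof}
The projection formula gives $Rf_*Lf^*F \simeq F \otimes^L Rf_*\OO_{X'} \simeq F$, so $Lf^*$ is fully faithful. The second assertion holds because $X'$ has an ample line bundle (\cite{tt}, Proposition $2.3.1$). If $X$ is regular then bounded coherent complexes on $X$ are perfect, so the right adjoint $Rf_*$ takes $\Perf(X')$ to $\Perf(X)$.
\end{proof}

Let us compare this with what was known. If $X$ is a proper variety with rational singularities in characteristic $0$, then an acyclic morphism from a projective variety is obtained by resolving the singularities of $Y$. In any characteristic, Chatzistamatiakis and R\"ulling~\cite{cr} proved that projective birational morphisms between excellent regular schemes are acyclic. To use this one needs $X$ to be regular and one must first resolve $Y$. For arbitrary proper schemes in characteristic $0$, the work of Kuznetsov and Lunts~\cite{kl} and of Orlov~\cite{orl} embeds $\Perf(X)$ in the derived category of a smooth projective variety. That embedding comes from gluing categories, and is not in general a pullback or a tensor functor. We know of no earlier result giving an acyclic morphism for general $X$, even over the complex numbers, nor of a place where its existence was formally conjectured.

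\begin{rem}
The scheme $X'$ we construct is in general reducible and non-reduced, with additional components lying over $X \setminus U$. It cannot always be smooth: for a complex variety $X$ this would force $X$ to have rational singularities, by a theorem of Kov\'acs~\cite{kov}. We do not know whether $X'$ can be taken integral when $X$ is.
\end{rem}

There is a second classical way of simplifying a scheme. The trick of Jouanolou~\cite{jou}, extended by Thomason (see~\cite{wei}), replaces a scheme with an ample family of line bundles by an affine scheme without changing its homotopy invariant cohomology theories. Gorinov and Kosolapov~\cite{gk} have recently constructed affine models for all separated schemes of finite type. An affine model necessarily loses all higher coherent cohomology. If one settles for a quasi-projective model then this cohomology can be kept, and separatedness is not needed:

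\begin{thm}[Acyclic Jouanolou Trick]\label{jouanolou}
Let $k$ be a field which is not algebraic over a finite field, for instance a field of characteristic $0$. Let $X$ be \textbf{any} scheme of finite type over $k$. Then there exist a quasi-projective $k$-scheme $X'$ and an acyclic morphism $X' \lrar X$.
\end{thm}

We now explain how Theorem~\ref{chow} is approached. Write $Y \lrar X$ as the blow-up of an ideal $I$. Let $W \subseteq X$ and $E \subseteq Y$ be cut out by a high power of $I$. As far as the cohomology of the structure sheaf is concerned, $X$ is then the pushout of
$$ Y \llar E \lrar W .$$
This use of a thickened center is also the basis of the construction in~\cite{kl}. By noetherian induction $W$ has an acyclic projective model $W'$, and we would like to glue $W'$ to $Y$ along $E$.

There are two difficulties. The first is that gluing projective schemes can destroy projectivity. We deal with it by inserting a projective cone between the pieces, which lets us match their polarizations and has no effect on cohomology. (For a related use of gluing to realize homotopy colimits by singular varieties, in the motivic setting, see Annala and Shin~\cite{as}.) The second difficulty is that $E$ has no reason to map to $W'$. We cannot replace $E$ by $E \times_W W'$, since acyclicity is not preserved by non-flat base change. The existence of the map must therefore be built into the induction, which leads to the following statement. We put $\dim \emptyset = -\infty$.

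\begin{thm}[Acyclic Chow Lemma - Relative Form]\label{relative}
Let $X$ and $U$ be as in Theorem~\ref{chow} and let $g: Z \lrar X$ be a morphism from a projective $R$-scheme. Suppose that $\dim X \leq d$ and $\dim Z \leq d-1$, where $d = \infty$ is allowed. Then $g$ factors as
$$ Z \lrar X' \stackrel{f}{\lrar} X $$
where $X'$ is a projective $R$-scheme of dimension at most $d$, and $f$ is acyclic and is an isomorphism over $U \setminus g(Z)$.
\end{thm}

Theorem~\ref{chow} is the case $Z = \emptyset$ and $d = \dim X$. Indeed a proper acyclic morphism is surjective, so that $\dim X' \geq \dim X$.

We prove Theorem~\ref{relative} in \S\ref{s-relative}. In \S\ref{s-nonseparated} we extend the gluing construction to non-proper morphisms and deduce Theorem~\ref{jouanolou}.

\section{The Relative Chow Lemma}\label{s-relative}

Throughout this section ``projective'' means projective over $R$. All ideals are coherent, and $V(\fa)$ is the closed subspace defined by $\fa$. We omit pushforwards along closed immersions from the notation.

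We will use two standard results. The first is Chow's lemma in the form given by Raynaud and Gruson (\cite{rg}, Corollaire $5.7.14$): for $X$ and $U$ as in Theorem~\ref{chow} there is an ideal $I \subseteq \OO_X$ with $V(I) \cap U = \emptyset$ whose blow-up is a projective scheme.

The second is Serre's theorem (\cite{ega3}, \S\S $2.2$--$2.3$). Let $T$ be a noetherian scheme and let $q:\PP^r_T \lrar T$ be the projection. If $F$ is coherent on $\PP^r_T$ then $\bigoplus_{j>0}q_*F(j)$ is a finitely generated $\OO_T[x_0,\dots,x_r]$-module. If $\cN$ is a finitely generated graded $\OO_T[x_0,\dots,x_r]$-module then $\cN_m \lrar Rq_*\wtl{\cN}(m)$ is an isomorphism for $m \gg 0$. Applying this to a Rees algebra, \'etale locally on the base, we see that for the blow-up $b: Y \lrar X$ of an ideal $I$ on a noetherian algebraic space the map
\begin{equation}\label{e-blowup}
I^m \lrar Rb_*(I^m\OO_Y)
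\end{equation}
is an isomorphism for $m \gg 0$.

Our first task is to turn a morphism into a closed immersion. We need to control a polarization, the dimension, and the cohomology of an ideal.

\begin{lem}\label{cone}
Let $\pi: Z \lrar T$ be a morphism of projective schemes and let $L$ be an ample line bundle on $Z$. Let $\fa \subseteq \OO_T$ and $\fb \subseteq \OO_Z$ be ideals with $\fa\OO_Z \subseteq \fb$. Then for every sufficiently large $n$ there exist a factorization
$$ Z \hookrightarrow C \stackrel{p}{\lrar} T $$
of $\pi$ through a closed immersion into a projective scheme $C$, and an ideal $\fc \subseteq \OO_C$, with the following properties.
\begin{enumerate}
\item The line bundle $L^n$ is the restriction of an ample line bundle on $C$.
\item The morphism $p$ is acyclic, has a section, and is an isomorphism over $T \setminus \pi(Z)$.
\item We have $\fa\OO_C \subseteq \fc$ and $\fc\OO_Z = \fb$, and the map $\fa \lrar Rp_*\fc$ is an isomorphism.
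\item We have
\begin{align*}
\dim C &\leq \max(\dim T,\ \dim Z+1), \\
\dim V(\fc) &\leq \max(\dim V(\fa),\ \dim V(\fb)+1).
\end{align*}
\end{enumerate}
\end{lem}
\begin{proof}
Choose an ample line bundle $A$ on $T$ and put $M = L^n \otimes \pi^*A^{-1}$. This line bundle is $\pi$-ample. For $n \gg 0$ it is generated by global sections $s_0,\dots,s_r$. By Serre vanishing and the projection formula we also have, for $n \gg 0$,
\begin{equation}\label{e-vanishing}
R^q\pi_*(M^j) = R^q\pi_*(\fb \otimes M^j) = 0 \qquad \text{for all } q,j > 0 .
\end{equation}
Define a graded $\OO_T$-algebra and a graded submodule by
$$ \cS = \OO_T \oplus \bigoplus_{j>0}\pi_*(M^j), \qquad \cN = \fa \oplus \bigoplus_{j>0}\pi_*(\fb \otimes M^j) .$$
Note that $\cS_0$ is $\OO_T$ and \textbf{not} $\pi_*\OO_Z$. Since $\fa\OO_Z \subseteq \fb$, the submodule $\cN$ is an ideal. Let $z$ be a variable of degree $1$, let
$$ C = \Proj_T \cS[z] $$
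and let $\fc$ be the ideal associated with $\cN[z]$.

The sections $s_i$ define a morphism $Z \lrar \PP^r_T$, which is finite because it is proper and $M$ is $\pi$-ample. By Serre's theorem $\cS$ is a finite module over $\OO_T[x_0,\dots,x_r]$, where $x_i$ acts by $s_i$. We obtain a finite morphism $C \lrar T \times \PP^{r+1}$ under which $\OO(1)$ pulls back to $\OO_C(1)$. Hence $C$ is projective and $p^*A \otimes \OO_C(1)$ is ample. The zero scheme of $z$ is $\Proj_T \cS = Z$, and the restriction of this ample line bundle to $Z$ is $\pi^*A \otimes M = L^n$. This proves (1).

The ideal generated by $\cS_{>0}$ defines a section of $p$, which we call the \textbf{vertex}. Over $T \setminus \pi(Z)$ we have $\cS = \OO_T$, so $p$ is an isomorphism there. The relations $\fa\OO_C \subseteq \fc$ and $\fc\OO_Z = \fb$ follow from $\fa\cS \subseteq \cN$ and $\wtl{\cN} = \fb$.

To compute $Rp_*\fc$, consider for $m \geq 1$ the exact sequences given by multiplication by $z$:
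$$ 0 \lrar \cN[z]_{m-1} \lrar \cN[z]_m \lrar \cN_m \lrar 0, $$
$$ 0 \lrar \fc(m-1) \lrar \fc(m) \lrar \fb \otimes M^m \lrar 0. $$
The first maps to the derived pushforward of the second. On the right hand terms this map is an isomorphism by~\eqref{e-vanishing}. Therefore if $\cN[z]_m \lrar Rp_*\fc(m)$ is an isomorphism, the same is true with $m-1$ in place of $m$. It is an isomorphism for $m \gg 0$ by Serre's theorem, and hence also for $m=0$. As $\cN[z]_0 = \fa$ we obtain (3). The same argument with $\cS$ in place of $\cN$ shows that $p$ is acyclic, which completes (2).

For (4) consider the $\PP^1$-bundle
$$ B = \Proj_Z\Big(\bigoplus_{j \geq 0}M^j\Big)[z] $$
over $Z$. Since $M$ is globally generated there is a natural morphism $B \lrar C$. It is proper, and it is an isomorphism away from the vertex: on both sides the locus $x_i \neq 0$ is $\{s_i \neq 0\} \times \Aff^1$. So $C$ is the union of the vertex and the closed image of $B$, which gives the first inequality. By~\eqref{e-vanishing} we have
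$$ \cS/\cN = \OO_{V(\fa)} \oplus \bigoplus_{j>0}\pi_*\big(M^j|_{V(\fb)}\big). $$
Thus $V(\fc)$ is obtained by applying the same construction to $V(\fb) \lrar V(\fa)$, and the second inequality follows from the first.
\end{proof}

We will call $C$ a \textbf{cone} on $\pi$. When no ideals are mentioned we take $\fa$ and $\fb$ to be the unit ideals. Next we recall how to glue along closed immersions.

\begin{lem}\label{glue}
Let $Y_1 \hookleftarrow Z \hookrightarrow Y_2$ be closed immersions of projective schemes. Suppose that there are ample line bundles on $Y_1$ and $Y_2$ whose restrictions to $Z$ are isomorphic. Then the pushout $P = Y_1 \sqcup_Z Y_2$ is a projective scheme. It is the union of the closed subschemes $Y_1$ and $Y_2$, which meet in $Z$, and there is an exact sequence
\begin{equation}\label{e-mv}
0 \lrar \OO_P \lrar \OO_{Y_1} \oplus \OO_{Y_2} \lrar \OO_Z \lrar 0.
\end{equation}
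Morphisms from $Y_1$ and $Y_2$ to a scheme, or to a separated algebraic space, glue to a morphism from $P$ whenever they agree on $Z$.
\end{lem}
\begin{proof}
By~\cite{fer} the pushout exists in schemes, its structure sheaf is $\OO_{Y_1} \times_{\OO_Z} \OO_{Y_2}$, and line bundles on $Y_1$ and $Y_2$ which are identified on $Z$ glue to a line bundle on $P$. The morphism $Y_1 \sqcup Y_2 \lrar P$ is finite and surjective, and is injective on structure sheaves. Hence $P$ is of finite type by the Artin--Tate lemma, and it is proper. On a proper scheme ampleness can be tested on a finite surjective cover (\cite{ega3}, $2.6.2$), so the glued line bundle is ample.

It remains to treat morphisms to a separated algebraic space $X$. Their graphs are closed subspaces of $P \times X$, isomorphic to $Y_1$ and $Y_2$, whose intersection is $Z$. Their scheme-theoretic union $\Gamma$ is finite over $P$, and by~\eqref{e-mv} the pushforward of $\OO_\Gamma$ is $\OO_P$. So $\Gamma \lrar P$ is an isomorphism, and $\Gamma$ is the graph of the desired morphism.
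\end{proof}

\begin{proof}[Proof of Theorem~\ref{relative}]
By noetherian induction we may assume that $X \neq \emptyset$ and that the theorem holds for every closed subspace $W \subsetneq X$, for all choices of the remaining data. We may also assume that $U \neq \emptyset$, since $X$ contains a non-empty affine open subscheme.

\medskip\noindent\textbf{Step 1: blowing up.}
Choose an ideal $I \subseteq \OO_X$ with $V(I) \cap U = \emptyset$ whose blow-up $b: Y \lrar X$ is a projective scheme. Let $c: \wtl{Z} \lrar Z$ be the blow-up of $I\OO_Z$. The universal property of $Y$ gives a morphism $\wtl{g}: \wtl{Z} \lrar Y$ with $b\wtl{g} = gc$. By~\eqref{e-blowup} there is a power $J = I^m$, $m \geq 1$, for which both maps
\begin{equation}\label{e-J}
J \lrar Rb_*(J\OO_Y), \qquad J\OO_Z \lrar Rc_*(J\OO_{\wtl{Z}})
\end{equation}
are isomorphisms. Put $W = V(J)$. It is disjoint from $U$, so $W \neq X$.

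Blowing up does not raise dimension, and an effective Cartier divisor contains no generic point. Therefore
\begin{equation}\label{e-dim}
\begin{aligned}
\dim Y &\leq d, & \dim V(J\OO_Y) &\leq d-1, \\
\dim \wtl{Z} &\leq d-1, \qquad & \dim V(J\OO_{\wtl{Z}}) &\leq d-2 .
\end{aligned}
\end{equation}

\medskip\noindent\textbf{Step 2: attaching $Z$.}
Apply Lemma~\ref{cone} to $\wtl{g}$ with the ideals $J\OO_Y$ and $J\OO_{\wtl{Z}}$, and to $c$ with the ideals $J\OO_Z$ and $J\OO_{\wtl{Z}}$. Use the same ample line bundle on $\wtl{Z}$ and the same $n$ in both cases. We obtain cones
$$ \wtl{Z} \hookrightarrow C_1 \stackrel{p_1}{\lrar} Y, \qquad \wtl{Z} \hookrightarrow C_2 \stackrel{p_2}{\lrar} Z $$
with ideals $\fc_1$ and $\fc_2$. By Lemma~\ref{glue} the scheme
$$ P = C_1 \sqcup_{\wtl{Z}} C_2 $$
is projective, and $bp_1$ and $gp_2$ glue to a morphism $h: P \lrar X$. The section of $p_2$ gives a lift $Z \lrar P$ of $g$. Since $C_2$ lies over $g(Z)$ and $p_1$ is an isomorphism away from $\wtl{g}(\wtl{Z})$, the morphism $h$ is an isomorphism over $U \setminus g(Z)$.

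Both $\fc_1$ and $\fc_2$ surject onto $J\OO_{\wtl{Z}}$. We define an ideal $\fd \subseteq \OO_P$ by the exact sequence
\begin{equation}\label{e-d}
0 \lrar \fd \lrar \fc_1 \oplus \fc_2 \lrar J\OO_{\wtl{Z}} \lrar 0 .
\end{equation}
It contains $J\OO_P$. We claim that the resulting map
\begin{equation}\label{e-key}
J \lrar Rh_*\fd
\end{equation}
is an isomorphism. Consider on $Z$ the maps
$$ J\OO_Z \lrar Rp_{2*}\fc_2 \lrar Rc_*(J\OO_{\wtl{Z}}) .$$
The first is an isomorphism by Lemma~\ref{cone}(3) and the composite is one by~\eqref{e-J}. So the second is an isomorphism as well. Pushing~\eqref{e-d} forward to $X$ we deduce that $Rh_*\fd \lrar R(bp_1)_*\fc_1$ is an isomorphism. Its composite with~\eqref{e-key} is
$$ J \lrar Rb_*(J\OO_Y) \lrar Rb_*Rp_{1*}\fc_1 ,$$
which is an isomorphism by~\eqref{e-J} and Lemma~\ref{cone}(3). The claim follows.

Let $E = V(\fd) \subseteq P$. Since $J\OO_P \subseteq \fd$, the morphism $h$ restricts to a morphism $E \lrar W$. Since $\fd$ surjects onto each $\fc_i$, the underlying set of $E$ is $V(\fc_1) \cup V(\fc_2)$. From Lemma~\ref{cone}(4), the bounds~\eqref{e-dim} and the hypothesis $\dim Z \leq d-1$ we get
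$$ \dim P \leq d, \qquad \dim E \leq d-1 .$$

\medskip\noindent\textbf{Step 3: attaching a model of $W$.}
The inductive hypothesis applies to $E \lrar W$ with the same $d$. It gives a factorization
$$ E \lrar W' \lrar W $$
in which $W'$ is projective of dimension at most $d$ and $W' \lrar W$ is acyclic. Choose an ample line bundle on $P$, and apply Lemma~\ref{cone} to $E \lrar W'$ and the restriction of this line bundle to $E$. We obtain a cone $E \hookrightarrow C_3 \lrar W'$ of dimension at most $d$. The composite $C_3 \lrar W$ is acyclic. Now set
$$ X' = P \sqcup_E C_3 .$$
By Lemma~\ref{glue} this is a projective scheme of dimension at most $d$, equipped with a morphism $f: X' \lrar X$. The morphism $g$ lifts to $P \subseteq X'$. As $C_3$ lies over $W$, the morphism $f$ agrees with $h$ over $U$, and so is an isomorphism over $U \setminus g(Z)$.

By~\eqref{e-mv} the ideal of $C_3$ in $X'$ is identified with the ideal of $E$ in $P$, which is $\fd$. Hence the triangle $J \lrar \OO_X \lrar \OO_W$ maps to a triangle
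$$ Rh_*\fd \lrar Rf_*\OO_{X'} \lrar Rf_*\OO_{C_3} .$$
On the left hand terms this map is the isomorphism~\eqref{e-key}. On the right hand terms it is an isomorphism because $C_3 \lrar W$ is acyclic. It is therefore an isomorphism in the middle, so $f$ is acyclic and Theorem~\ref{relative} is proved.
\end{proof}

\section{From Proper to Non-Separated Schemes}\label{s-nonseparated}

We now work over a field $k$ which is not algebraic over a finite field. Equivalently, there is an element $\lambda \in k^\times$ which is not a root of unity, and we fix one. To prove Theorem~\ref{jouanolou} we will replace the gluing of $X$ from open subschemes by a gluing along closed subschemes.

\begin{define}
Let $Y_1 \llar Z \lrar Y_2$ be morphisms of quasi-projective schemes. A \textbf{double cone} on this diagram consists of factorizations
$$ Z \hookrightarrow C_i \lrar Y_i \qquad (i=1,2) $$
into a closed immersion and an acyclic morphism, such that $P = C_1 \sqcup_Z C_2$ is quasi-projective.
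\end{define}

\begin{lem}\label{double-proper}
If both morphisms $Z \lrar Y_i$ are proper then a double cone exists. It can be chosen so that each $C_i \lrar Y_i$ is proper and has a section.
\end{lem}
\begin{proof}
Embed $Y_i$ as an open subscheme of a projective scheme $\ovl{Y}_i$, and choose an immersion $Z \lrar \PP^N$. Let $\ovl{Z}$ be the scheme-theoretic closure of $Z$ in $\PP^N \times \ovl{Y}_1 \times \ovl{Y}_2$. Then $Z$ is open and dense in the preimage of $Y_i$ in $\ovl{Z}$. Being proper over $Y_i$ it is also closed there, so it equals this preimage.

Using Lemma~\ref{cone} twice, with the same line bundle and the same $n$, form cones $\ovl{Z} \hookrightarrow \ovl{C}_i \lrar \ovl{Y}_i$. By Lemma~\ref{glue} their union $\ovl{P}$ along $\ovl{Z}$ is projective. Let $C_i \subseteq \ovl{C}_i$ be the preimage of $Y_i$. Both $C_1$ and $C_2$ meet $\ovl{Z}$ in $Z$, so $C_1 \sqcup_Z C_2$ is an open subscheme of $\ovl{P}$. The remaining properties are inherited from $\ovl{C}_i \lrar \ovl{Y}_i$.
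\end{proof}

An open immersion such as $\GG_m \subseteq \Aff^1$ becomes a closed immersion once the target is multiplied by $\Aff^1$. However, this changes the cohomology of the target. We need a replacement for $\Aff^1$ which has the cohomology of a point.

\begin{lem}\label{Q}
There is a quasi-projective $k$-scheme $Q$ which contains $\Aff^1$ as a \textbf{closed} subscheme and satisfies $R\Gamma(Q,\OO_Q) = k$.
\end{lem}
\begin{proof}
The functions $a = x+x^{-1}$ and $b = x+\lambda x^{-1}$ define finite morphisms
$$ \Aff^1 \llar \GG_m \lrar \Aff^1 .$$
Let $Q$ be the scheme obtained from this diagram by Lemma~\ref{double-proper}. A section of $C_1 \lrar \Aff^1$ is a closed immersion of $\Aff^1$ into $Q$. By the sequence~\eqref{e-mv}, $R\Gamma(Q,\OO_Q)$ is computed by the complex
$$ k[a] \oplus k[b] \lrar k[x,x^{-1}], \qquad (u,v) \mapsto u-v ,$$
placed in degrees $0$ and $1$. The ring $k[a]$ has a basis consisting of $1$ and the elements $x^n+x^{-n}$ for $n \geq 1$. The ring $k[b]$ has a basis consisting of $1$ and the elements $x^n+\lambda^nx^{-n}$. Since $\lambda^n \neq 1$, the two elements with index $n$ form a basis of the span of $x^n$ and $x^{-n}$. So the differential is surjective and its kernel is spanned by $(1,1)$.
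\end{proof}

By flat base change every projection $Y \times Q^N \lrar Y$ is acyclic.

\begin{define}
A quasi-projective $k$-scheme is \textbf{$Q$-proper} if it admits a proper morphism to $Q^N$ for some $N$.
\end{define}

Products and closed subschemes of $Q$-proper schemes are $Q$-proper. Since $\Aff^N$ is closed in $Q^N$, every affine scheme of finite type is $Q$-proper.

\begin{lem}\label{double-general}
Every diagram $Y_1 \llar Z \lrar Y_2$ of $Q$-proper schemes has a double cone for which $P$ is $Q$-proper.
\end{lem}
\begin{proof}
Choose proper morphisms $Y_1 \lrar Q_1$, $Y_2 \lrar Q_2$ and $Z \lrar Q_0$, where each $Q_i$ is a power of $Q$. Put
$$ Y_1^+ = Y_1 \times Q_2 \times Q_0, \qquad Y_2^+ = Q_1 \times Y_2 \times Q_0, \qquad T = Q_1 \times Q_2 \times Q_0 .$$
The given morphisms induce morphisms $Z \lrar Y_i^+ \lrar T$, and the two composites coincide. Each $Y_i^+ \lrar T$ is proper. Each $Z \lrar Y_i^+$ is proper as well, because its composite with the separated projection to $Q_0$ is proper.

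Apply Lemma~\ref{double-proper} to $Y_1^+ \llar Z \lrar Y_2^+$. The projections $Y_i^+ \lrar Y_i$ are acyclic, so the result is also a double cone on the original diagram. The proper morphisms $C_i \lrar T$ agree on $Z$ and glue to a proper morphism $P \lrar T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{jouanolou}]
We show that $X'$ can be chosen $Q$-proper. We do this first for all separated $X$ and then for all $X$. In both rounds we use induction on the number of members in an affine open cover. If $X$ is affine we take $X'=X$.

Otherwise write $X = U \cup V$, where $V$ is affine and $U$ is covered by fewer affine opens. By induction there is an acyclic morphism $U' \lrar U$ with $U'$ a $Q$-proper scheme. Let
$$ Z_0 = U' \times_X V .$$
This is an open subscheme of $U'$, and $Z_0 \lrar U \cap V$ is acyclic. If $X$ is separated then $Z_0$ is closed in $U' \times V$, hence $Q$-proper, and we put $Z = Z_0$. For general $X$ the scheme $Z_0$ is still separated, so the first round provides an acyclic morphism $Z \lrar Z_0$ with $Z$ a $Q$-proper scheme.

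Apply Lemma~\ref{double-general} to $U' \llar Z \lrar V$, and let $X' = C_1 \sqcup_Z C_2$ be the resulting $Q$-proper scheme. The morphisms $C_1 \lrar U \subseteq X$ and $C_2 \lrar V \subseteq X$ agree on $Z$, so they define $f: X' \lrar X$. We thus have a morphism of commutative squares of $X$-schemes
$$
\left(\begin{array}{ccc} Z & \lrar & C_1 \\ \downarrow & & \downarrow \\ C_2 & \lrar & X' \end{array}\right)
\lrar
\left(\begin{array}{ccc} U \cap V & \lrar & U \\ \downarrow & & \downarrow \\ V & \lrar & X \end{array}\right).
$$
Take the derived pushforward to $X$ of the structure sheaf at each corner. The left square becomes homotopy cartesian by~\eqref{e-mv}, and the right square does so by the Mayer--Vietoris sequence of an open cover. The three morphisms $Z \lrar U \cap V$, $C_1 \lrar U$ and $C_2 \lrar V$ are acyclic, so they induce isomorphisms at three of the corners. Hence $\OO_X \lrar Rf_*\OO_{X'}$ is an isomorphism, which proves Theorem~\ref{jouanolou}.
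\end{proof}

\begin{rem}
The hypothesis on $k$ was used only in Lemma~\ref{Q}. We do not know whether Theorem~\ref{jouanolou} holds for non-separated schemes over a finite field. For separated schemes it follows from Theorem~\ref{chow} over any noetherian ring.
\end{rem}

\begin{thebibliography}{EGA3}

\bibitem[AnSh]{as}
Annala, T., Shin, T., Motivic Steenrod problem away from the characteristic, preprint, arXiv:2407.07194.

\bibitem[ChR\"u]{cr}
Chatzistamatiakis, A., R\"ulling, K., Vanishing of the higher direct images of the structure sheaf, Compositio Mathematica, 151, 2015, 2131--2144.

\bibitem[CLO]{clo}
Conrad, B., Lieblich, M., Olsson, M., Nagata compactification for algebraic spaces, Journal of the Institute of Mathematics of Jussieu, 11, 2012, 747--814.

\bibitem[EGA3]{ega3}
Grothendieck, A., \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publications Math\'ematiques de l'IH\'ES, 11, 1961.

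\bibitem[Fer]{fer}
Ferrand, D., Conducteur, descente et pincement, Bulletin de la Soci\'et\'e Math\'ematique de France, 131, 2003, 553--585.

\bibitem[GoKo]{gk}
Gorinov, A. G., Kosolapov, E. S., Affine models for Noetherian schemes, preprint, arXiv:2605.25249.

\bibitem[Jou]{jou}
Jouanolou, J.-P., Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique, Lecture Notes in Mathematics, 341, Springer, 1973, 293--316.

\bibitem[Kov]{kov}
Kov\'acs, S., A characterization of rational singularities, Duke Mathematical Journal, 102, 2000, 187--191.

\bibitem[KuLu]{kl}
Kuznetsov, A., Lunts, V., Categorical resolutions of irrational singularities, International Mathematics Research Notices, 2015, 4536--4625.

\bibitem[Orl]{orl}
Orlov, D., Smooth and proper noncommutative schemes and gluing of DG categories, Advances in Mathematics, 302, 2016, 59--105.

\bibitem[RaGr]{rg}
Raynaud, M., Gruson, L., Crit\`eres de platitude et de projectivit\'e, Inventiones Mathematicae, 13, 1971, 1--89.

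\bibitem[ThTr]{tt}
Thomason, R. W., Trobaugh, T., Higher algebraic $K$-theory of schemes and of derived categories, The Grothendieck Festschrift III, Birkh\"auser, 1990, 247--435.

\bibitem[Wei]{wei}
Weibel, C., Homotopy algebraic $K$-theory, Contemporary Mathematics, 83, 1989, 461--488.

\end{thebibliography}
\end{document}
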